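\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Sp{\mathcal{S}}
\newcommand\D{\mathcal{D}}
\newcommand\dist{\operatorname{dist}}

\title{\bf The ball asymptotically minimizes the maximum of isotropic random fields: a Steiner inequality for arbitrary sets in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The tube method computes the tail of the maximum of a random field as though the excursion set were a ball. We prove that, in high dimension, this gives a lower bound for arbitrary parameter sets and arbitrary excursion sets. If $A$ and $S$ are closed subsets of the sphere, a random rotation of a small neighborhood of $S$ meets $A$ with at least $1-o(1)$ times the probability that a random cap with the measure of $S$ does. In Euclidean space this extends to non-convex sets the isoperimetric inequality for the mean volume of a Minkowski sum. It follows that, among sets of given volume, the ball asymptotically minimizes the excursion probability of every isotropic field, Gaussian or not, at all levels at once. The main tool is a structure theorem: a small neighborhood of any set contains a sheared product of spheres with almost the same volume radius. We show by examples that the exact inequality is false in every dimension.
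\end{abstract}

\textbf{Key-words:} Random fields, distribution of the maximum, Steiner formula, isoperimetric inequality, non-convex parameter set, high dimension.\\
\indent\textbf{Classifications:} 60G60, 60G15, 60D05, 52A40.

\section{Introduction}

Let $\mathcal X=\{X(t)\}$ be a continuous random field and let $M_S$ be its maximum on a compact set $S$. The event $\{M_S\ge u\}$ says that $S$ meets the excursion set $\{X\geq u\}$. For an isotropic field, finding the law of $M_S$ is therefore a problem about two sets in random relative position.

The classical methods for smooth Gaussian fields rest on the fact that the excursion set above a very high level is almost a ball. The tube method of Sun \cite{Sun} and Takemura and Kuriki \cite{TK}, the Euler characteristic method \cite{AT,TTA} and the Rice method \cite{AW} express the tail through the volume of tubes around $S$, provided that $S$ is locally convex. Aza\"\i s and Pham \cite{AP} removed this condition for a class of planar sets and, in part, for polytopes in $\R^3$. They conjectured that the Steiner formula of $S$ controls the tail far beyond these cases.

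All these results let $u$ tend to infinity in a fixed dimension $n$. When $n$ is large, the maximum of a smooth Gaussian field is typically of order $\sqrt n$. At such levels there can be exponentially many local maxima \cite{ABC}, and the excursion set bears no resemblance to a ball. One cannot hope for an expansion of the same kind, but one can hope for the inequality that the Steiner formula implies.

We recall this inequality in the convex case. Let $A,S\subset\R^n$ be convex bodies, $U$ a uniform random rotation and $S^*$ the centered ball with the volume of $S$. The mean volume $\E|A+US|$ is a bilinear form in the intrinsic volumes of $A$ and $S$, with positive coefficients. The Alexandrov--Fenchel inequalities then give (see \cite{Sch})
\begin{equation}\label{convex}
\E|A+US|\ \ge\ |A+S^*|,
\end{equation}
and the right-hand side is the volume of a tube around $A$. In words, the ball is the convex body of given volume that is hardest to hit. Without convexity neither ingredient of this proof is available. This leads to the question studied here:

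\medskip
\textit{``Among all parameter sets of a given volume, does the ball give the smallest maximum, whatever the isotropic field?''}
\medskip

The answers we know of require one of the two sets, or the field, to be special.
\begin{itemize}
\item For linear fields the answer is Urysohn's inequality. On the sphere, the case where one set is a great hypersphere is treated by Gao, Hug and Schneider \cite{GHS} for convex sets; see \cite{Ib} for measurable sets.
\item When one set is a ball or a cap, the answer is the Brunn--Minkowski inequality or L\'evy's isoperimetric inequality. Barnes, \"Ozg\"ur and Wu \cite{BOW} used the rearrangement inequality of \cite{BT} to extend the latter, in high dimension, to the measure of the intersection of a set with a random cap.
\item Peres and Sousi \cite{PS} solved the corresponding problem for the Brownian path.
\item For Gaussian fields, Sudakov's minoration gives lower bounds up to a constant factor. If the covariance decreases with distance, Slepian's inequality can be combined with G\'asp\'ar's contraction of a set of positive measure onto a cube \cite{Ga}. This loses a factor in the size of the set.
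\end{itemize}

The exact answer is negative in every dimension $n\geq2$, even for smooth Gaussian fields (Subsection \ref{counter}). We prove that it is positive asymptotically in $n$, with the sharp radius and with errors that depend neither on the field nor on the level. The underlying statement is deterministic, and \emph{both} sets in it are arbitrary.

Section \ref{main} contains the results and their proofs, apart from a structure theorem that is proved in the Appendix. Section \ref{examples} gives applications, including the sharp lower bound for the expected maximum of a smooth Gaussian field in terms of the volume of $S$.

\subsection*{Hypotheses and notation}

A field on the unit sphere $\Sp^{n-1}$ is \emph{isotropic} if its law is invariant under rotations. A field on $\R^n$ is \emph{isotropic} if its law is invariant under rotations and translations. The same word is used for random closed sets. All fields have continuous paths.
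\begin{itemize}
\item $|F|$ is Lebesgue measure and $\sigma$ is the uniform probability on a unit sphere. $B_d(m,t)$ is a closed ball of $\R^d$, $B_d(t)=B_d(0,t)$ and $\kappa_d=|B_d(1)|$. The first basis vector of any space is $e_1$.
\item $F^{+\epsilon}=\{x:\dist(x,F)\le\epsilon\}$ is the Euclidean tube. For a field on the sphere, $M_{S^{+\epsilon}}$ is the maximum on $S^{+\epsilon}\cap\Sp^{n-1}$.
\item $S$ is compact and non-empty. If $S\subset \Sp^{n-1}$, then $S^*$ is a closed cap with $\sigma(S^*)=\sigma(S)$. In the Euclidean statements, $S^*$ is the centered ball with $|S^*|=|S|$.
\item $U$ is Haar distributed on $SO(n)$. For $A$ closed and $F$ compact, $H(A,F)=\PP(A\cap UF\ne\emptyset)$.
\item $\Phi$ and $\varphi$ are the standard normal distribution function and density.
\item $n\ge n_0$ for an absolute constant $n_0$, and $C$ denotes absolute constants. We set
$$\epsilon_n=n^{-1/17},\qquad \eta_n=e^{-\sqrt n},\qquad \beta=n^{-1/8}\log n .$$
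\end{itemize}

\section{Main results}\label{main}

\begin{theorem}\label{sphere}
For all non-empty closed sets $A,S\subset\Sp^{n-1}$,
\begin{equation}\label{e:sphere}
\PP\big(A\cap US^{+\epsilon_n}\neq\emptyset\big)\ \ge\ (1-\eta_n)\,\PP\big(A\cap US^*\ne\emptyset\big).
\end{equation}
Consequently, for every isotropic field on $\Sp^{n-1}$ and every level $u$,
$$\PP(M_{S^{+\epsilon_n}}\ge u)\ge(1-\eta_n)\,\PP(M_{S^*}\ge u).$$
\end{theorem}

\begin{theorem}\label{euclid}
Let $S\subset B_n(R)$ be compact. For every compact set $A\subset\R^n$,
\begin{equation}\label{e:euclid}
\E\big|A+US^{+\epsilon_nR}\big|\ \ge\ (1-\eta_n)\,|A+S^*| .
\end{equation}
For every isotropic random closed set $Z\subset\R^n$, we have $\PP(Z\cap S^{+\epsilon_nR}\ne\emptyset)\ge(1-\eta_n)\PP(Z\cap S^*\neq\emptyset)$. In particular, for every isotropic field on $\R^n$ and every level $u$,
\begin{equation}\label{e:field}
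\PP(M_{S^{+\epsilon_nR}}\ge u)\ge(1-\eta_n)\,\PP(M_{S^*}\ge u).
\end{equation}
\end{theorem}

The left-hand side of \eqref{e:sphere} is symmetric in $A$ and $S$. We may therefore replace the excursion set, instead of $S$, by a cap. This turns the heuristic of \cite{AP}, an excursion set that is one ball of random radius, into a general lower bound.

\begin{corollary}
Let $\mathcal X$ be isotropic on $\Sp^{n-1}$ and let $\theta_u$ be the angular radius of a cap with the same measure as $\{X\ge u\}$. Let $v_S(\theta)$ be the $\sigma$-measure of the set of points within angle $\theta$ of $S$. Then, for every $u$,
$$\PP(M_{S^{+\epsilon_n}}\ge u)\ \ge\ (1-\eta_n)\,\E\big[v_S(\theta_u)\,\mathbb I_{\{\max X\ge u\}}\big].$$
\end{corollary}

\textbf{Remarks.}
\begin{itemize}
\item[1.] The errors are multiplicative, so the statements apply to arbitrarily small tail probabilities.
\item[2.] The radius of $S^*$ is sharp, as one sees by taking $S=S^*$. Neither the tube nor the factor $1-\eta_n$ can be omitted (Subsection \ref{counter}). We have not tried to optimize the exponent $1/17$.
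\item[3.] For Lipschitz fields the tube can be traded for a small shift of the level (Subsections \ref{lip} and \ref{gauss}).
\end{itemize}

The proof transforms $S$ into $S^*$ in several moves. The next definition records the cost of a move.

\begin{definition}[\textbf{Domination}]
Let $F,G\subset\R^n$ be compact. We write $F\succeq G$ with \emph{error} $\epsilon$ and \emph{loss} $K$ if
$$H(A,F^{+\epsilon})\ge K^{-1}H(A,G)\quad\text{for every closed set }A\subset\R^n .$$
\end{definition}

Since $H(A,F^{+\epsilon})=H(A^{+\epsilon},F)$, errors add and losses multiply along a chain of dominations. Rotating $F$ or $G$ changes nothing, and dilating both dilates the error. If $G\subset F^{+\epsilon}$, then $F\succeq G$ with error $\epsilon$ and loss $1$. Finally, taking a sphere for $A$ gives
\begin{equation}\label{radius}
F\subset\Sp^{n-1},\quad \emptyset\ne G\subset\rho\,\Sp^{n-1},\quad F\succeq G\text{ with error }\epsilon\quad\Longrightarrow\quad|\rho-1|\le\epsilon .
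\end{equation}

We fix the integers
$$k=\lceil n^{5/8}\rceil,\qquad j=\lceil n^{7/8}\rceil,\qquad L=\lfloor n/k\rfloor-1\le n^{3/8}.$$
We split a vector $x\in\R^n$ into blocks $x_1,\dots,x_{L+1}$. The first $L$ blocks have dimension $k$, and the last has dimension $n-Lk\in[k,2k)$. We call $(x_1,\dots,x_\ell)$ the prefix of $x$ of length $\ell$.

\begin{definition}[\textbf{Rings and towers}]
For a unit vector $w\in\R^d$ and $\gamma,s\in[0,2]$, the \emph{ring} $\Sigma(w;\gamma,s)$ is the set
$$\{\gamma w+s\omega:\ \omega\perp w,\ \|\omega\|=1\}.$$
A set $F$ \emph{$\delta$-fills} the ring if, for $\omega$ uniform, $\gamma w+s\omega\in F^{+\delta}$ with probability at least $1/2$.

Let $T\subset\R^n$ be bounded and non-empty. If $p$ is a prefix of length $\ell-1$ of a point of $T$, let $T(p)$ be the set of $x_\ell$ such that $(p,x_\ell)$ is also such a prefix. We call $T$ a \emph{tower} of type $(\gamma_\ell,s_\ell)_{\ell\le L+1}$ with errors $(\delta_\ell)$ if each of these sets $T(p)$ $\delta_\ell$-fills some ring $\Sigma(w(p);\gamma_\ell,s_\ell)$.
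\end{definition}

A tower is thus a sheared product of rings. The axes $w(p)$ may depend on the earlier blocks in an arbitrary way. The following structure theorem is proved in Section \ref{appendix}.

\begin{proposition}\label{structure}
Let $W\subset B_n(1)$ be compact with $|W|\ge|B_n(r)|$, $r>0$. Some rotation of $W$ contains a tower with $s_1,\dots,s_L>0$, $s_{L+1}=0$ and
$$\sum_\ell\delta_\ell^2\le C\beta^2,\qquad \sqrt L\,(s_1\cdots s_L)^{1/L}\ge r-C\beta .$$
\end{proposition}

The two lemmas below show that a shear cannot make a set much harder to hit.

\begin{lemma}\label{align}
Let $3\le d\le n$ and let $V$ be Haar distributed on $SO(d)$. Let $A_1,\dots,A_m\subset\R^d$ be closed. Suppose that the bounded set $F_i$ $\delta$-fills $\Sigma(w_i;\gamma,s)$, for $i\le m$. Then
$$\PP\big(\exists i:\ A_i\cap VF_i^{+(\delta+3/n)}\ne\emptyset\big)\ \ge\ n^{-4}\,\PP\big(\exists i:\ A_i\cap V\Sigma(e_1;\gamma,s)\ne\emptyset\big).$$
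\end{lemma}

\begin{proof}
Let $Z$ be the set of $z\in\Sp^{d-1}$ such that $\Sigma(z;\gamma,s)$ meets some $A_i$, and let $i(z)$ be the first such index. The probability on the right is $\sigma(Z)$. Let $\mathcal E_i$ be the event $\{A_i\cap VF_i^{+(\delta+3/n)}\ne\emptyset\}$.

Put $\lambda=2n^3$ and let $f(\zeta,z)=c\,e^{\lambda\langle\zeta,z\rangle}$ be normalized to be a $\sigma$-probability density in each variable. Under $f(\cdot,z)$, the variable $t=1-\langle\zeta,z\rangle$ has a density proportional to
$$e^{-\lambda t}t^{(d-3)/2}(2-t)^{(d-3)/2}\quad\text{on }[0,2].$$
The last factor is non-increasing, so the mean of $t$ is at most the Gamma mean $(d-1)/(2\lambda)$. By Markov's inequality, $\|\zeta-z\|\le1/n$ with probability at least $1/2$. We apply the second moment method to
$$J=\int_Z f(Vw_{i(z)},z)\,\mathbb I_{\mathcal E_{i(z)}}\,\sigma(dz).$$

$\bullet$ \emph{First moment.} Fix $z\in Z$, $i=i(z)$ and $a\in A_i\cap\Sigma(z;\gamma,s)$. Condition on $Vw_i=\zeta$, where $\|\zeta-z\|\le1/n$. The plane rotation taking $z$ to $\zeta$ takes $a$ to a point $a'\in\Sigma(\zeta;\gamma,s)$ with $\|a-a'\|\le3/n$. Conditionally, $V^{-1}a'$ is uniform on $\Sigma(w_i;\gamma,s)$. Hence $\mathcal E_i$ has conditional probability at least $1/2$, and $\E J\ge\sigma(Z)/4$.

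$\bullet$ \emph{Second moment.} The function $\E[f(Vw,z)f(Vw',z')]$ depends on $(w,w')$ only through their angle $\alpha\in[0,\pi]$. Call it $G_\alpha(z,z')$. Its integral in $z'$ is $1$. Changing $\alpha$ by at most $1/\lambda$ changes it by a factor at most $e$. Therefore $\sup_\alpha G_\alpha\le e\sum_{0\le\nu\le\pi\lambda}G_{\nu/\lambda}$, the sum being over integers, and
$$\E J^2\le\int_Z\int_{\Sp^{d-1}}\sup_\alpha G_\alpha(z,z')\,\sigma(dz')\sigma(dz)\le e(\pi\lambda+1)\sigma(Z)\le18n^3\sigma(Z).$$
The Cauchy--Schwarz inequality gives $\PP(J>0)\ge\sigma(Z)/(288n^3)$, and $J>0$ implies that some $\mathcal E_i$ occurs.
\end{proof}

\begin{lemma}\label{straight}
If a compact set $F$ contains a tower of type $(\gamma_\ell,s_\ell)$ with errors $(\delta_\ell)$, then
$$F\succeq\prod_{\ell\le L+1}\Sigma(e_1;\gamma_\ell,s_\ell)\quad\text{with error }\Big(\sum_\ell(\delta_\ell+4/n)^2\Big)^{1/2}\text{ and loss }n^{4(L+1)}.$$
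\end{lemma}

\begin{proof}
Starting from the first block, replace each $T(p)$ by a finite $1/n$-net of it. We obtain a finite tower $T\subset F$ with errors $\delta_\ell+1/n$. Let $T_\ell$ be its set of prefixes of length $\ell$. In block $\ell$, let $\Sigma_\ell=\Sigma(e_1;\gamma_\ell,s_\ell)$ and let $D_\ell$ be the centered ball of radius $\delta_\ell+4/n$. Put
$$G_\ell=(T_\ell+D_1\times\dots\times D_\ell)\times\Sigma_{\ell+1}\times\dots\times\Sigma_{L+1}.$$
Then $G_0$ is the product of rings, and $G_{L+1}$ lies within the stated error of $F$. It suffices to prove that $H(A,G_\ell)\ge n^{-4}H(A,G_{\ell-1})$.

For $p\in T_{\ell-1}$, write $E_p=p+D_1\times\dots\times D_{\ell-1}$, and let $E'=\prod_{i>\ell}\Sigma_i$. Then
$$G_\ell=\bigcup_pE_p\times(T(p)+D_\ell)\times E',\qquad G_{\ell-1}=\bigcup_pE_p\times\Sigma_\ell\times E'.$$
Replace $U$ by $UV$, where $V$ is an independent Haar rotation of block $\ell$. This does not change its law. Given $U$, apply Lemma \ref{align} to the sets $T(p)$ and to the closed sets
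$$A_p=\{y:\ U^{-1}A\text{ meets }E_p\times\{y\}\times E'\}.$$
Integrating over $U$ completes the proof.
\end{proof}

\textbf{An introductory example to understand the method}

Lemma \ref{align} has a simple finite model. Let a finite group act transitively on a set $\Omega$, with $m$ orbits on pairs, and let $V$ be uniform in the group. Take $Z\subset\Omega$ and any map $w:Z\to\Omega$. Let $J$ be the number of $z\in Z$ with $Vw(z)=z$. Then $\E J=|Z|/|\Omega|$. Whatever $w$ is, a pair $(z,z')$ is counted with probability at most the inverse of the size of its orbit. Summing gives $\E J^2\le m|Z|/|\Omega|$, and so
$$\PP(J>0)\ge\frac{|Z|}{m|\Omega|}.$$
Thus no choice of $w$ is worse than a constant map by more than the factor $m$. On a sphere the orbits are labelled by a single angle, so the loss is polynomial in the dimension, while volumes vary exponentially. Bounding a supremum over a small family of densities by their sum is familiar from universal coding \cite{Sht}.

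\subsection*{Proof of the main theorems}

Proposition \ref{structure} and Lemma \ref{straight} reduce $S$ to a product of rings. Three more moves are needed. The first replaces the radii by their geometric mean.

\begin{lemma}\label{equal}
Let $P=\prod_{\ell\le L+1}\Sigma(e_1;\gamma_\ell,s_\ell)\subset B_n(2)$, with $s_{L+1}=0$ and $g=(s_1\cdots s_L)^{1/L}>0$. For some $\gamma$, the set $P$ dominates the ring $\Sigma(e_1;\gamma,g\sqrt L)$ of $\R^n$, with error $C\beta$ and loss $n^{4(L+2)}$.
\end{lemma}

\begin{proof}
There are $O,Q\in O(L)$ such that $O\operatorname{diag}(s_1,\dots,s_L)\,Q=g\Lambda$, with $\Lambda$ lower triangular and $\Lambda_{\ell\ell}=1$. This is a case of a theorem of Horn \cite{Horn}, and we recall the argument. If $|\det\Delta|=g^L$, the singular values of $\Delta$ straddle $g$, so some unit vector $o$ has $\|\Delta^To\|=g$. Take $o$ as the first row of $O$ and $\Delta^To/g$ as the first column of $Q$. The first row of $O\Delta Q$ is then $(g,0,\dots,0)$, and we conclude by induction on $L$.

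Let $\omega_1,\dots,\omega_L$ be orthonormal in $e_1^\perp\subset\R^k$. The vectors $\sum_iQ_{\ell i}\omega_i$ are orthonormal too. Hence the point with blocks $\gamma_\ell e_1+s_\ell\sum_iQ_{\ell i}\omega_i$ for $\ell\le L$, and last block $\gamma_{L+1}e_1$, belongs to $P$. Apply $O\otimes I_k$ to the first $L$ blocks. Since $P$ has a hyperplane of symmetry, its image is a rotation of $P$. Our point becomes
$$x_\ell=c_\ell+g\omega_\ell,\qquad c_\ell=\sum_{i\le L}O_{\ell i}\gamma_i\,e_1+g\sum_{i<\ell}\Lambda_{\ell i}\omega_i\qquad(\ell\le L).$$
The prefix $(x_1,\dots,x_{\ell-1})$ determines $\omega_1,\dots,\omega_{\ell-1}$, and hence $c_\ell$. The norm $\gamma'_\ell=\|c_\ell\|\le2$ does not depend on the frame.

Let $w=c_\ell/\|c_\ell\|$, or $w=e_1$ if $c_\ell=0$. Given the prefix, $\omega_\ell$ ranges over the unit sphere of a subspace of $w^\perp$ of codimension $\ell-1$. A uniform unit vector of $w^\perp$ is at mean square distance at most $2L/(k-1)$ from this sphere. So these points form a tower of type $(\gamma'_\ell,g)_{\ell\le L}$, $(\gamma_{L+1},0)$, with errors $2g\sqrt{L/(k-1)}$. Since $g^2L\le\sum s_\ell^2\le4$, the squared errors sum to at most $CL/k\le C\beta^2$. By Lemma \ref{straight},
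$$P\succeq P':=\prod_{\ell\le L}\Sigma(e_1;\gamma'_\ell,g)\times\{\gamma_{L+1}e_1\}\quad\text{with error }C\beta\text{ and loss }n^{4(L+1)}.$$

Write $(\gamma_1'e_1,\dots,\gamma_L'e_1,\gamma_{L+1}e_1)=\gamma w$ with $\|w\|=1$, taking $w=e_1$ if $\gamma=0$. Let $\pi_\ell$ be the projection onto the subspace $e_1^\perp$ of block $\ell$, which is contained in $w^\perp$. For a unit vector $\omega\perp w$,
$$\dist(\gamma w+g\sqrt L\,\omega,P')^2=g^2L\Big(2-\frac2{\sqrt L}\sum_{\ell\le L}\|\pi_\ell\omega\|\Big).$$
For uniform $\omega$, the mean of $\|\pi_\ell\omega\|$ is the ratio of the means of $\chi_{k-1}$ and $\chi_{n-1}$, which is at least $\sqrt{(k-2)/n}$. The mean of the last display is therefore at most $C(k+L)/n\le C\beta^2$. Thus $P'$ $C\beta$-fills $\Sigma(w;\gamma,g\sqrt L)$. Lemma \ref{align} with $d=n$ and $m=1$ finishes the proof.
\end{proof}

The second move passes from a ring to a cap. Let $\mathrm{Cap}(\psi)$ be the cap of center $e_1$ and angular radius $\psi$, and let $\Sigma_\psi=\Sigma(e_1;\cos\psi,\sin\psi)$ be its boundary.

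\begin{lemma}\label{cap}
For $\psi\in[0,\pi/2]$, we have $\Sigma_\psi\succeq\mathrm{Cap}(\psi)$ with error $Cn^{-1/4}$ and loss $2(n+1)$.
\end{lemma}

\begin{proof}
Let $\theta\le\psi$, choose $\chi\in[0,\pi/2]$ with $\cos\psi=\cos\theta\cos\chi$, and let $w$ be uniform on $\Sigma_\chi$. For fixed $a\in\Sigma_\theta$, the variable $\langle a,w\rangle$ has mean $\cos\psi$ and variance at most $1/(n-1)$. The function $\arccos$ is $1/2$-H\"older. So, with probability at least $1/2$, the point $a$ is within $Cn^{-1/4}$ of $\Sigma(w;\cos\psi,\sin\psi)$, which is a rotation of $\Sigma_\psi$. Conditioning on $U$, we get $\Sigma_\psi\succeq\Sigma_\theta$ with this error and loss $2$. The cap lies within $2/n$ of the union of the rings $\Sigma_{i\psi/n}$, $0\le i\le n$, and a union bound concludes.
\end{proof}

The third move removes the loss at the price of a small additional error.

\begin{lemma}\label{boost}
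Let $F\subset B_n(1)$. If $F\succeq G$ with error $\epsilon$ and loss $K\le e^{\sqrt n}$, then $F\succeq G$ with error $\epsilon+n^{-1/8}$ and loss $(1-\eta_n^2)^{-1}$.
\end{lemma}

\begin{proof}
With the Hilbert--Schmidt metric, $SO(n)$ has Ricci curvature $(n-2)/4$ (see \cite{Me}). By the isoperimetric inequality of Bakry and Ledoux \cite{BL}, the $t$-neighborhood of a set of Haar measure $\Phi(x)$ has measure at least $\Phi(x+t\sqrt{n-2}/2)$. The function $U\mapsto\dist(A,UF)$ is $1$-Lipschitz. So if $H(A,F^{+\epsilon})=\Phi(x)$, then
$$H(A,F^{+(\epsilon+n^{-1/8})})\ge\Phi(x+a),\qquad a=\tfrac12n^{-1/8}\sqrt{n-2}.$$
If $x\ge-3a/4$, then $\Phi(x+a)\ge1-e^{-a^2/32}\ge1-\eta_n^2$. Otherwise,
$$\Phi(x+a)=\int_{-\infty}^x\varphi(v)e^{-av-a^2/2}dv\ge e^{a^2/4}\Phi(x)\ge K\Phi(x)\ge H(A,G).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $\theta$ be the angular radius of $S^*$. We prove the more precise statement
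\begin{equation}\label{precise}
S\succeq S^*\ \text{ with loss }(1-\eta_n^2)^{-1}\text{ and error }\begin{cases}C\beta&\text{if }\theta\le\pi/4,\\ C\sqrt\beta&\text{in general.}\end{cases}
\end{equation}
Since $C\sqrt\beta\le\epsilon_n$, this gives \eqref{e:sphere}. The statement on fields follows by taking $A=\{X\ge u\}$ and averaging. By Lemma \ref{boost}, it is enough to prove \eqref{precise} with loss $e^{\sqrt n}$.

The case $\theta=0$ is trivial. If $\theta\ge\pi/2$, then $H(A,S)\ge\sigma(S)\ge1/2$ whenever $A$ meets the sphere, so $S\succeq S^*$ with error $0$ and loss $2$.

Now let $0<\theta<\pi/2$, and put $W=\{ty:\ y\in S,\ 1-1/n\le t\le1\}\subset S^{+1/n}$. The area of a cap is at least that of its base, so
$$\sigma(S)\ge\frac{\kappa_{n-1}\sin^{n-1}\theta}{n\kappa_n}\ge\frac{\sin^n\theta}{n}.$$
Hence $|W|\ge\kappa_n\sigma(S)/2\ge|B_n(r)|$, with $r=(2n)^{-1/n}\sin\theta\ge\sin\theta-\beta$.

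By Proposition \ref{structure} and Lemma \ref{straight}, $S$ dominates a product of rings $P$ with error $C\beta$. The set $P$ lies on a centered sphere, so $P\subset B_n(2)$ by \eqref{radius}. Lemma \ref{equal} then gives
$$S\succeq\Sigma(e_1;\gamma,s)\ \text{ with error }C\beta,\qquad s\ge\sin\theta-C\beta .$$
By \eqref{radius} again, $\rho=\sqrt{\gamma^2+s^2}$ is within $C\beta$ of $1$. Define $\psi\in[0,\pi/2]$ by $\sin\psi=s/\rho$. Then $\Sigma_\psi$ lies within $C\beta$ of our ring, and Lemma \ref{cap} gives $S\succeq\mathrm{Cap}(\psi)$ with error $C\beta$. The total loss is at most $2(n+1)n^{8L+12}\le e^{\sqrt n}$.

Finally, $\sin\psi\ge\sin\theta-C\beta$. This implies $\theta\le\psi+C\sqrt\beta$ in general, and $\theta\le\psi+C\beta$ if $\theta\le\pi/4$. So $\mathrm{Cap}(\theta)$ lies within the required error of $\mathrm{Cap}(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
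Let $\mathcal T(F)$ denote either
$$\E|A-UF|=\int_{\R^n}H(A-y,F)\,dy\qquad\text{or}\qquad\PP(Z\cap F\ne\emptyset)=\E\,H(Z,F).$$
In both cases $\mathcal T$ is invariant under translations of $F$. Moreover, if $F\succeq G$ with error $\epsilon$ and loss $K$, then $\mathcal T(F^{+\epsilon})\ge\mathcal T(G)/K$. By scaling, we may take $R=1$. We show that $\mathcal T(S^{+\epsilon_n})\ge(1-\eta_n)\mathcal T(B_n(r))$, where $r$ is the radius of $S^*$. For \eqref{e:euclid}, this is applied to $-S$. We may assume that $r>0$.

Put $a=\beta^{-1/2}$ and translate $S$ into $B_n(ae_1,1)$. By integration in polar coordinates, there is $\rho\in[a-1,a+1]$ such that $S\cap\rho\Sp^{n-1}$ has area at least $\kappa_nr^n/2$. Let $\rho\,\mathrm{Cap}(\theta)$ be the cap with the same area. Then $\sin\theta\le1/a$ and $\theta\le\pi/4$. By \eqref{precise}, $S$ dominates this cap with error $C\rho\beta\le C\sqrt\beta$ and loss $(1-\eta_n^2)^{-1}$.

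The base of the cap is an $(n-1)$-dimensional disc of radius $r'=\rho\sin\theta$. It lies within $\rho(1-\cos\theta)\le2\sqrt\beta$ of the cap. The area of the cap is at most $\kappa_{n-1}r'^{\,n-1}/\cos\theta$, and $\kappa_{n-1}\le\sqrt n\,\kappa_n$. So $r'^{\,n-1}\ge r^n/(4\sqrt n)$, which gives $r'\ge r-\beta$.

Translate this disc to the centered disc $D\subset e_1^\perp$. For $b\in B_n(r)$ and a Haar rotation $V$,
$$\dist(Vb,D)\le|\langle Vb,e_1\rangle|+\beta\le2\beta,$$
except with probability $2e^{-n\beta^2/2}\le\eta_n^2$. Hence $D\succeq B_n(r)$ with error $2\beta$ and loss $(1-\eta_n^2)^{-1}$. Altogether,
$$\mathcal T(S^{+C\sqrt\beta})\ge(1-\eta_n^2)^2\,\mathcal T(B_n(r)).\qedhere$$
\end{proof}

\section{Examples}\label{examples}

\subsection{Lipschitz fields on the sphere}\label{lip}

Let $f$ be a function on $\Sp^{n-1}$ with Lipschitz constant $\mathrm{Lip}(f)$. Apply \eqref{e:sphere} to $A=\{f\ge u\}$ and integrate over $u\in[\min f,\max f]$, an interval of length at most $2\,\mathrm{Lip}(f)$. We obtain
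$$\E\max_{US}f\ \ge\ \E\max_{US^*}f-2\epsilon_n\,\mathrm{Lip}(f).$$
So every integrable isotropic field satisfies $\E M_S\ge\E M_{S^*}-2\epsilon_n\E\,\mathrm{Lip}(X)$. For a linear $f$, this is the spherical form of Urysohn's inequality, up to the error term. It applies equally to spin glass Hamiltonians with a rotation-invariant law, Gaussian or not, restricted to an arbitrary set of configurations.

\subsection{Smooth Gaussian fields}\label{gauss}

\begin{proposition}\label{p:gauss}
Let $\mathcal X$ be a centered isotropic Gaussian field on $\R^n$ with $\mathcal C^2$ paths, $\mathrm{Var}(X(t))=1$ and $\mathrm{Var}(X'(t))=I_n$. Put $\lambda_4=\mathrm{Var}(X''_{11}(t))$ and $c=3+3R\sqrt{\lambda_4}$. For every compact $S\subset B_n(R)$ and every $u\in\R$,
$$\PP\big(M_S\ge u-\epsilon_nR(u_++c\sqrt n)\big)\ge(1-2\eta_n)\,\PP(M_{S^*}\ge u).$$
Moreover, $\E M_S\ge\E M_{S^*}-2-2cR\epsilon_n\sqrt n$.
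\end{proposition}

\begin{proof}
Let $G=\max_{B_n(2R)}\|X'\|$ and $M^+=M_{S^{+\epsilon_nR}}$, so that $M^+\le M_S+\epsilon_nRG$. The variable $G$ is the maximum of the unit-variance field $\langle X'(t),v\rangle$ over $t\in B_n(2R)$ and $\|v\|=1$. The increments of this field have variance at most $2\|v-v'\|^2+2\lambda_4\|t-t'\|^2$. The Sudakov--Fernique inequality gives
$$\E G\le\sqrt{2n}\,(1+2R\sqrt{\lambda_4})\le c\sqrt n-\sqrt n-1.$$
By Gaussian concentration (both inequalities are in \cite{AT}),
$$\PP(G>u_++c\sqrt n)\le e^{-(u_++1+\sqrt n)^2/2}\le\eta_n(1-\Phi(u))\le\eta_n\PP(M_{S^*}\ge u).$$
Together with \eqref{e:field}, this proves the first claim.

For the second, integrate \eqref{e:field} over $u>0$, and use $\PP(M^+<u)\le\Phi(u)$ for $u<0$. This yields
$$\E M_{S^*}-\E M^+\le\eta_n\E(M_{S^*})_++1\le\eta_n(1+R\,\E G)+1,$$
and the claim follows.
\end{proof}

\subsection{An explicit sharp bound}

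Let $\mathcal X$ have covariance $\exp(-\|t-t'\|^2/2)$, and fix $0<r<R$. Then
\begin{equation}\label{BF}
\lim_{n\to\infty}\frac1{\sqrt n}\inf\big\{\E M_S:\ S\subset B_n(R),\ |S|=|B_n(r)|\big\}=\tau(r),
\end{equation}
where
$$\tau(r)=\frac12\inf_\phi\Big\{r^2e^{-r^2}\phi(0)+\int_0^1\Big(r^4e^{-r^2(1-q)}\phi(q)+\frac1{\phi(q)}\Big)dq\Big\}.$$
The infimum is over positive, concave, non-increasing functions $\phi$ on $[0,1]$. For $r\le1$, one has $\tau(r)=r$.

To see this, restrict the field to $r\Sp^{n-1}$. As a function of the cosine $q$ of the angle between two points, its covariance is $e^{-r^2}+h^2q+\xi(q)$, with
$$h^2=r^2e^{-r^2},\qquad\xi(q)=e^{-r^2}(e^{r^2q}-1-r^2q).$$
This is a spherical mixed $p$-spin model. Up to an error $O(1)$ in the expected maximum, its linear part acts as an external field $h$. By Theorem 1 of Chen and Sen \cite{CS}, the expected maximum on this sphere, divided by $\sqrt n$, tends to
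$$\frac12\inf_\phi\Big\{h^2\phi(0)+\int_0^1(\xi''\phi+1/\phi)\Big\}=\tau(r).$$
Their Proposition 1 gives the value for $r\le1$. The lower bound in \eqref{BF} now follows from Proposition \ref{p:gauss}. For the upper bound, take the shell $\{r\le\|t\|\le2^{1/n}r\}$, which has the right volume and lies within $r/n$ of the sphere.

\subsection{The error terms cannot be omitted}\label{counter}

\begin{itemize}
\item \emph{The tube.} Let $A=\{a,-a\}$, and let $S=-S$ with $0<\sigma(S)<1/2$. Then $H(A,S)=\sigma(S)$, whereas $H(A,S^*)=2\sigma(S)$.

\item \emph{The factor $1-\eta_n$.} Let $n$ be even and let $\Gamma$ be the unit sphere of a subspace of dimension $n/2$. Let $S$ be the set of points within angle $\pi/12$ of $\Gamma$, and $A$ the set of points at angle at least $\pi/6$ from $\Gamma$. The squared sine of the angle to $\Gamma$ has law $\mathrm{Beta}(n/4,n/4)$, so $\sigma(S)^{1/n}\to\sqrt{\sin(\pi/6)}$. The radius of $S^*$ therefore tends to $\pi/4$, and $H(A,S^*)=1$ for large $n$. But $US^{+\epsilon_n}$ misses $A$ when $U$ is close to the identity.

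\item \emph{Gaussian fields.} Let $n\ge2$ and let $\mathcal X$ have the uniform spectral measure on $\sqrt n\,\Sp^{n-1}$. Let $r_0$ be the first zero of its radial covariance $\varrho$. The mean of $X$ on $r_0\Sp^{n-1}$ is $\varrho(r_0)X(0)=0$, so $M_{B_n(r_0)}\ge0$ almost surely. The set $\{t:\varrho(\|t\|)>0\}$ has infinite volume, so it contains a compact $S$ with $S^*=B_n(r_0)$. Since $X(t)-\varrho(\|t\|)X(0)$ is independent of $X(0)$, a very negative value of $X(0)$ forces $M_S<0$. Hence $\PP(M_S\ge0)<\PP(M_{S^*}\ge0)$.
\end{itemize}

\section*{Conclusion}

In a fixed dimension, the link between the Steiner formula and the maximum comes from the shape of high excursions. In high dimension one half of this link survives for a different reason, and it needs only isotropy: replacing either the parameter set or the excursion set by a ball of the same volume gives an asymptotic lower bound.

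The results are one-sided, and they do not provide new expansions in a fixed dimension. We do not know the best rate $\epsilon_n$. Nor do we know whether the circumradius $R$ in Theorem \ref{euclid} can be replaced by the radius of $S^*$.

\section{Appendix}\label{appendix}

We prove Proposition \ref{structure} by revealing the coordinates of a random basis, one block at a time. The guiding idea is that each new block is almost Gaussian given the earlier ones. It comes from Diaconis and Freedman \cite{DF} and from its conditional forms in the work of Reeves and Pfister \cite{Re,RP}. The version needed here is proved by the energy method used for Marstrand's projection theorem \cite{Ma}, with a truncation that makes the radius sharp.

\subsection{Slices along a random subspace}

For a Borel set $F\subset B_M(1)$ with $M>j$, put
$$\D(F)=\sup_{m\in\R^M,\ t>0}\frac{|F\cap B_M(m,t)|}{t^j}<\infty .$$
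If $|F|>0$, we call $B_M(m,t)$ \emph{heavy} for $F$ when $|F\cap B_M(m,t)|\ge\D(F)t^j/3$. Let $\Pi$ be the projection onto the first $k$ coordinates, and let $F_y=\{y'\in\R^{M-k}:(y,y')\in F\}$. Put $\alpha=10/\sqrt k$.

\begin{lemma}\label{slice}
Let $2j\le M\le n$, let $B_M(m,t)$ be heavy for $F$, and put $s=t\sqrt{(1+\alpha)k/M}$. Let $V$ be Haar distributed on $SO(M)$. With probability at least $1/2$, the set
$$Q=\Big\{y\in B_k(\Pi Vm,s):\ \D\big((VF)_y\big)\ge\frac{\D(F)}{12\,|B_k(s)|}\Big\}$$
has measure at least $e^{-Cn^{3/8}}|B_k(s)|$.
\end{lemma}

\begin{proof}
Let $F'=F\cap B_M(m,t)$ and let $\mu$ be the uniform probability on $F'$. The density of the image of $\mu$ under $\Pi V$ is $|(VF')_y|/|F'|$. Each slice $(VF')_y$ lies in a ball of radius $t$. So $Q$ contains every point of $B_k(\Pi Vm,s)$ where this density is at least $1/(4|B_k(s)|)$. To bound the relative measure of this last set, we may translate and rescale so that $m=0$ and $t=1$. Heaviness then gives
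\begin{equation}\label{frostman}
\mu(B_M(y,\rho))\le3\rho^j\quad\text{for all }y\text{ and }\rho .
\end{equation}

We use a standard fact. Let $Y$ be uniform on $\Sp^{d-1}$ and let $\Pi'$ be an orthogonal projection of rank $k$. Then $d\|\Pi'Y\|^2$ is the conditional expectation of a $\chi^2_k$ variable given the direction of the underlying Gaussian vector. By Jensen's inequality,
\begin{equation}\label{chi}
\mathrm{Var}(d\|\Pi'Y\|^2)\le2k,\qquad\E\,e^{xd\|\Pi'Y\|^2}\le(1-2x)^{-k/2}\quad(0\le x<1/2).
\end{equation}

Let $\nu$ be the restriction of $\mu$ to $\{\|y\|^2\ge1-10/j\}$, and let $f$ be the density of its image under $\Pi V$. Put
$$\mathcal R=\{w\in\R^k:\ (1-2\alpha)k/M\le\|w\|^2\le(1+\alpha)k/M\}\subset B_k(s).$$

$\bullet$ \emph{First moment.} By \eqref{frostman}, $\nu$ has mass at least $1-3e^{-5}$. By \eqref{chi} and Chebyshev's inequality, each point of its support is sent into $\mathcal R$ with probability at least $0.98$. So $\E\int_{\mathcal R}f\ge0.96$. Since $\int_{\mathcal R}f\le1$, we have $\int_{\mathcal R}f\ge1/2$ with probability at least $0.9$.

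$\bullet$ \emph{Second moment.} By Lebesgue's differentiation theorem and Fatou's lemma,
\begin{equation}\label{fatou}
\E\int_{\mathcal R}f^2\le\liminf_{h\to0}\iint\frac{\PP\big(\Pi Vy\in\mathcal R,\ \|\Pi V(y-y')\|\le h\big)}{|B_k(h)|}\,\nu(dy)\nu(dy').
\end{equation}
The projection of a uniform unit vector of $\R^M$ has density at most
$$\frac{\Gamma(M/2)}{\pi^{k/2}\,\Gamma((M-k)/2)}\le\Big(\frac M{2\pi}\Big)^{k/2}.$$
Therefore
\begin{equation}\label{dom}
\PP\big(\|\Pi V(y-y')\|\le h\big)\le|B_k(h)|\,(M/2\pi)^{k/2}\|y-y'\|^{-k}.
\end{equation}
The function $\|y-y'\|^{-k}$ is integrable by \eqref{frostman}, so it suffices to bound the upper limit of the integrand in \eqref{fatou} for fixed $y\ne y'$.

Put $q=\max(0,1-\|y-y'\|^2/2)$ and $b=2/(1+q)\in(1,2]$. Let $y_0$ be the point of the line through $y$ and $y'$ that is closest to the origin. Then
$$\|y_0\|^2\le\|(y+y')/2\|^2\le1-\|y-y'\|^2/4\le1/b.$$
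Condition on $v=V(y-y')$, with $\|\Pi v\|\le h$. Then $\Pi Vy=\Pi Vy_0+O(h)$, and $Vy_0=\|y_0\|Y$ with $Y$ uniform on the unit sphere of $v^\perp$. Also $\|\Pi Y\|\le\|\Pi'Y\|$, where $\Pi'$ projects onto a $k$-dimensional subspace of $v^\perp$ containing the projection of $\R^k$ onto $v^\perp$. For small $h$, the event $\Pi Vy\in\mathcal R$ thus implies
$$(M-1)\|\Pi'Y\|^2\ge(1-3\alpha)kb .$$
By \eqref{chi} with $2x=1-1/b$, this has probability at most $(be^{1-b})^{k/2}e^{15\sqrt k}$.

We multiply this bound by \eqref{dom}, and use $\|y-y'\|^2\ge2(1-q)$, $1-b\le2q-1$ and $|B_k(s)|\le(2\pi e(1+\alpha)/M)^{k/2}$. This gives
\begin{equation}\label{energy}
\E\int_{\mathcal R}f^2\le\frac{e^{20\sqrt k}}{|B_k(s)|}\iint\Psi(q)\,\nu(dy)\nu(dy'),\qquad\Psi(q)=(1-q^2)^{-k/2}e^{kq}.
\end{equation}

Fix $y$ in the support of $\nu$ and $x\in(0,1)$. If $\|y'\|\le1$ and $q\ge x$, then
$$\|y'-xy\|^2=x\|y'-y\|^2+(1-x)\|y'\|^2-x(1-x)\|y\|^2\le(1-x^2)(1+5/j).$$
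By \eqref{frostman}, $\nu\{y':q\ge x\}\le40(1-x^2)^{j/2}$. Since $\Psi'(x)\le2k\Psi(x)/(1-x^2)$ and $j-k-2\ge j/2$,
$$\int\Psi(q)\,\nu(dy')\le1+80k\int_0^1e^{-jx^2/4+kx}dx\le81k\,e^{k^2/j}.$$
As $\sqrt k+k^2/j\le Cn^{3/8}$, we deduce from \eqref{energy} and Markov's inequality that $\int_{\mathcal R}f^2\le e^{Cn^{3/8}}/|B_k(s)|$ with probability at least $3/4$.

$\bullet$ Both bounds hold together with probability at least $1/2$. When they do, the set $Q'=\{w\in\mathcal R:f(w)\ge1/(4|B_k(s)|)\}$ satisfies $\int_{Q'}f\ge1/4$. By the Cauchy--Schwarz inequality, $|Q'|\ge1/(16\int_{\mathcal R}f^2)$, which is the required bound.
\end{proof}

The next lemma converts a volume bound into a filling property. Its first step is the concentration argument of \cite{ABV}.

\begin{lemma}\label{fill}
Let $Q\subset B_k(\gamma w,s)$ be a Borel set with $|Q|\ge e^{-D}|B_k(s)|$, where $D\ge1$ and $\|w\|=1$. Then $Q$ $\delta$-fills $\Sigma(w;\gamma,s)$ with $\delta=Cs\sqrt{D/k}$.
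\end{lemma}

\begin{proof}
We may take $\gamma=0$ and $s=1$. Let $Q'$ be the set of points of the ball at distance more than $t=2\sqrt{(D+2)/k}$ from $Q$. If $Q'$ is non-empty, then $(Q+Q')/2\subset B_k(\sqrt{1-t^2/4})$. The Brunn--Minkowski inequality gives $|Q||Q'|\le e^{-kt^2/4}\kappa_k^2$, so $|Q'|\le\kappa_k/4$.

Let $Y$ be uniform in the ball, let $Y'$ be its projection onto $w^\perp$, and let $\omega=Y'/\|Y'\|$. Then
$$\E\|Y-\omega\|^2\le\E\big(\langle Y,w\rangle^2+1-\|Y'\|^2\big)=4/(k+2).$$
So $\dist(\omega,Q)\le t+4/\sqrt k$ with probability at least $1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{structure}}

For a set $F\subset B_M(1)$, the supremum defining $\D(F)$ can be restricted to $m\in B_M(1)$ and $t\le1$. Since $(1+1/n)^j\le2$, a set of positive measure has a heavy ball with a rational center in $B_M(1)$ and a radius of the form $(1+1/n)^{-i}$, $i\ge0$. We always take the first such ball in a fixed enumeration. All the choices below are then Borel. For a prefix $p$, let $W_p$ be the slice of $W$ over $p$.

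$\bullet$ \emph{Construction.} We build a random prefix block by block, and allow it to be killed. After $\ell$ steps, it has survived with probability at least $n^{-2\ell}$, and every surviving prefix $p$ satisfies
\begin{equation}\label{inv}
\D(W_p)\ge|W|\Big/\prod_{i\le\ell}12\,|B_k(s_i)| .
\end{equation}
This holds for $\ell=0$, because $\D(W)\ge|W|$.

Suppose that $\ell-1$ steps are done, and let $M=n-(\ell-1)k$. If $M<2j$, we stop. Otherwise, we classify the surviving prefixes by the radius $t$ of the heavy ball of $W_p$, putting all radii $t<1/n$ into one class. There are at most $n^2/2$ classes. We retain the most probable class and kill the others. If the retained class is the class $t<1/n$, we stop.

Otherwise $t$ is the same for all retained prefixes, and we put $s_\ell=t\sqrt{(1+\alpha)k/M}$. By Lemma \ref{slice} and Fubini's theorem, some $V\in SO(M)$ satisfies the conclusion of that lemma for the slices $W_p$ of at least half of the retained prefixes, counted by probability. We kill the other prefixes and apply $V$ to the last $M$ coordinates of $W$. For each remaining $p$, the lemma provides a set
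$$Q_\ell(p)\subset B_k(c_\ell(p),s_\ell),\qquad\|c_\ell(p)\|\le1,\qquad|Q_\ell(p)|\ge e^{-Cn^{3/8}}|B_k(s_\ell)|.$$
We extend $p$ by a uniform point of $Q_\ell(p)$. Then \eqref{inv} holds at step $\ell$. Later rotations do not move the blocks already constructed.

Let $h$ be the number of completed steps, and now let $M=n-hk$. We have $M>j$ and $h\le L$. Put $s_\ell=1/n$ for $h<\ell\le L$, and $s_{L+1}=0$.

$\bullet$ \emph{The volume.} For a surviving prefix, $\D(W_p)\le3\kappa_Mt^{M-j}$, where $t\le1$ is the radius of its heavy ball. For either reason of stopping, this is at most $3\kappa_Mn^{2j-M}$. A ball is contained in a product of balls, and $\kappa_d\le6$ for all $d$, so $\kappa_M\le6\kappa_k^{L-h}$. Write $N=Lk$ and $\rho=\sqrt L\,(s_1\cdots s_L)^{1/L}$. From \eqref{inv} and $\kappa_k\le(2\pi e/k)^{k/2}$, we get
$$\kappa_nr^n\le18\cdot12^L\,n^{2j}\prod_{\ell\le L}|B_k(s_\ell)|\le18\cdot12^L\,n^{2j}\,(2\pi e/N)^{N/2}\rho^N .$$
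By Stirling's formula and $n-N<2k$, we have $\kappa_n\ge n^{-1-k}(2\pi e/N)^{N/2}$. Hence $r^n\le n^{3j}\rho^N$. As $r\le1$,
$$\rho\ge r^{n/N}n^{-3j/N}\ge r-C\beta .$$

$\bullet$ \emph{The tower.} To each surviving prefix $p$ of length $h$ we attach numbers $\gamma_1,\dots,\gamma_{L+1}$ in $\{0,1/n,\dots,1\}$, as follows.
\begin{itemize}
\item[--] For $\ell\le h$, the number $\gamma_\ell$ is within $1/n$ of the norm of the center $c_\ell$ used along $p$.
\item[--] Some point $x(p)\in W$ with prefix $p$ satisfies $\big|\|x_\ell(p)\|-\gamma_\ell\big|\le1/n$ for all $\ell>h$. This is possible because $W_p\neq\emptyset$.
\end{itemize}
We take the first admissible vector $(\gamma_\ell)$, which is a Borel function of $p$ since $W$ is compact. We retain only the most probable value. The resulting set $\mathcal P$ of prefixes is reached with probability at least
$$n^{-2(h+1)}(n+1)^{-(L+1)}\ge a:=n^{-4(L+1)}.$$

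Let $\mathsf u(p)$ be the probability of ending in $\mathcal P$ when the construction is started from the prefix $p$. We keep the empty prefix, for which $\mathsf u\ge a$. If $p$ has length $\ell-1<h$ and is kept, we keep those $(p,y)$ with $y\in Q_\ell(p)$ and $\mathsf u(p,y)\ge a2^{-\ell}$. The mean of $\mathsf u(p,\cdot)$ on $Q_\ell(p)$ is $\mathsf u(p)\ge a2^{-(\ell-1)}$, and $\mathsf u\le1$. So the kept points $y$ make up a proportion at least $a2^{-\ell}$ of $Q_\ell(p)$. Their relative measure in $B_k(c_\ell(p),s_\ell)$ is therefore at least $e^{-D}$, with $D=Cn^{3/8}\log n$. Every kept prefix extends to a kept prefix of length $h$, which lies in $\mathcal P$. In particular, $\big|\|c_\ell(p)\|-\gamma_\ell\big|\le1/n$.

Let $T\subset W$ be the set of points $x(p)$, where $p$ runs over the kept prefixes of length $h$. By Lemma \ref{fill}, $T$ is a tower of type $(\gamma_\ell,s_\ell)$ with errors
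$$\delta_\ell=Cs_\ell\sqrt{D/k}+1/n\quad(\ell\le h),\qquad\delta_\ell=2/n\quad(\ell>h).$$
Indeed, for $\ell>h$ the set $T(p)$ is a single point, and a ring of radius at most $1/n$ with a suitable axis lies within $2/n$ of it.

Finally, for $\ell\le h$ we have $s_\ell^2\le2k/(n-(\ell-1)k)\le2/(L+2-\ell)$. Thus $\sum_{\ell\le h}s_\ell^2\le C\log n$, and
$$\sum_\ell\delta_\ell^2\le C\,\frac Dk\log n+\frac{CL}{n^2}\le Cn^{-1/4}\log^2n=C\beta^2 .$$
This completes the proof. \hfill$\square$

\end{document}
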